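# Symplectic double branched covers of 4–manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed oriented 4–manifold with $b^+>0$ has a double branched cover that is symplectic. We also prove that every closed contact 3–manifold has a strongly fillable double branched cover.

## 1. Introduction

A closed symplectic manifold $M^{2n}$ is almost complex and has a class $a\in H^2(M;\mathbb R)$ with $a^n>0$. It is conjectured that for $n>2$ nothing more is needed. In dimension four much more is needed: Taubes [22] showed, for example, that $\#_3\mathbb{CP}^2$ is not symplectic, although it satisfies both conditions. Eliashberg [6, Section 6] suggested that the additional obstructions should disappear after passing to a branched cover. We confirm this for all 4–manifolds that satisfy the cohomological condition, using covers of the smallest possible degree.

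**Theorem 1.1.** *Let $M$ be a closed connected oriented 4–manifold with $b^+(M)>0$. There is a double cover $\pi\colon\widetilde M\to M$, branched along a smoothly embedded closed surface, such that $\widetilde M$ has a symplectic form inducing the pulled back orientation. Moreover, given $a\in H^2(M;\mathbb Q)$ with $a^2>0$, the cover can be chosen so that $\pi^*a$ is a limit of symplectic classes.*

In particular, every closed orientable 4–manifold with $b_2\neq0$ is the quotient of a symplectic manifold by a smooth involution.

The closest earlier result is due to Fine and Panov [11]. They showed that every closed oriented manifold of even dimension receives a map of positive degree from a symplectic manifold. Their construction does not produce a branched cover and does not bound the degree. Donaldson's theorem [4] gives Theorem 1.1 when $M$ is already symplectic. In the opposite direction, Lin and Martelli [18] recently found symplectic 4–manifolds with hyperbolic double branched covers. The 3–dimensional analog of our result is Sakuma's theorem [21] that every closed orientable 3–manifold has a double branched cover fibering over the circle.

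For manifolds with boundary no cohomological condition is needed.

**Theorem 1.2.** *Let $X$ be a compact connected oriented 4–manifold, and let $\xi$ be a positive contact structure on $\partial X$ that is overtwisted on some component. There is a properly embedded surface $D\subset X$, with $\partial D$ transverse to $\xi$, and a double cover of $X$ branched along $D$ that is a strong symplectic filling of the contact branched cover of $(\partial X,\xi)$.*

**Corollary 1.3.** *Every closed connected contact 3–manifold has a strongly fillable double cover branched along a transverse link.*

Our plan resembles Etnyre's construction of contact structures on 5–manifolds [8]. He confines the difficulty to a model piece containing a full Lutz twist, which cannot be made symplectic but can be made contact after multiplying by a circle. What lies outside the model has an overtwisted concave boundary and is therefore flexible. We use a similar division of labor, but get the extra room from a branched cover.

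In Section 2 we split the manifold into copies of $S^1\times B^3$ and a symplectic piece $W$ with overtwisted concave boundary. In Section 4 we show that a double cover of $S^1\times B^3$ is $T^2\times D^2$, with a Lutz twisted torus as its boundary. This cover has a closed 2–form that degenerates only along the core torus. Section 3 shows how to continue the branch locus across $W$ as a symplectic surface. In Section 5 we choose that surface so that the core tori are homologically essential, and then perturb away the degeneracy.

Several ingredients have precedents. The splitting comes from work of Honda [17], Gay and Kirby [12], and Eliashberg and Murphy [7]. The final perturbation is the mechanism behind Giroux's weak fillings of the 3–torus [14], and is close to Gompf's way of making essential Lagrangians symplectic [15]. The surfaces of Section 3 are hats in the sense of Etnyre and Golla [9]. We build them using Mohsen's transversality theorem [19], in the spirit of [2, 3].

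**Remark 1.4.** Our branch surfaces need not be orientable. We do not prescribe the homotopy class of the almost complex structure on the cover. We also do not know whether the first assertion of Theorem 1.1 holds when $b^+=0$.

## 2. Preliminary results

Contact structures are always cooriented. A boundary component of a symplectic 4–manifold is *convex*, respectively *concave*, if the symplectic form has a primitive $\lambda$ near it such that $\lambda\wedge d\lambda$ is positive, respectively negative, for the boundary orientation. Equivalently, the Liouville field of $\lambda$ points out, respectively in.

### 2.1. Double branched covers

Let $E$ be a complex line bundle over $W$ and let $\sigma$ be a section of $E^2$ that is transverse to zero, also along $\partial W$. The set of square roots of $\sigma$ in $E$ is a double cover $W_\sigma\to W$ branched along $\sigma^{-1}(0)$.

Every double cover with cooriented branch locus $B$ has this form, with $\sigma$ inducing the given coorientation. To see this, take the flat line bundle associated with the cover away from $B$, and extend it over $B$ using a normal coordinate upstairs. The class $2c_1(E)$ is Poincaré dual to $B$.

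Now let $(W,\omega)$ be a compact symplectic 4–manifold whose boundary components are convex or concave, with contact structure $\xi=\ker\lambda|_{\partial W}$. Call a properly embedded symplectic surface $D$ *adapted* if $\partial D$ is transverse to $\xi$ and the projection $\xi\to TW/TD$ preserves orientation along $\partial D$. The cylinder over a transverse link in a symplectization is adapted.

Let $\pi\colon\widetilde W\to W$ be a double cover branched along an adapted surface $D$. Choose a 1–form $\tau$ on $\widetilde W$ that vanishes at the points of $\widetilde D=\pi^{-1}(D)$ and such that $d\tau$ is positive on the planes $\ker d\pi$ along $\widetilde D$. These planes are oriented by the coorientation of $D$. The next lemma is standard, compare [16].

**Lemma 2.1.** *For small $\epsilon>0$ the form $\pi^*\omega+\epsilon\,d\tau$ is symplectic. The primitive $\pi^*\lambda+\epsilon\tau$ makes each boundary component of $\widetilde W$ convex or concave, according to the type of its image.*

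*Proof.* We have
$$(\pi^*\omega+\epsilon\,d\tau)^2=\pi^*\omega^2+2\epsilon\,\pi^*\omega\wedge d\tau+O(\epsilon^2).$$
The first term is positive off $\widetilde D$, and the second is positive along $\widetilde D$. The boundary is treated in the same way. There the term of order $\epsilon$ along $\partial\widetilde D$ is $\pi^*\lambda\wedge d\tau$, which has the required sign because $D$ is adapted. ∎

The resulting contact structure on $\partial\widetilde W$ is the *contact branched cover*. Its definition involves only the boundary. Since the forms $\tau$ make up a convex set, Gray's theorem shows that it is well defined up to isotopy.

### 2.2. Overtwisted splittings

On $\mathbb R\times\mathbb R^3$, with coordinates $(t,x_1,x_2,x_3)$, set
$$g=x_3^2-\tfrac12(x_1^2+x_2^2),\qquad \lambda_0=g\,dt+x_3(x_2\,dx_1-x_1\,dx_2).$$
The form $\omega_0=d\lambda_0=-(dt\wedge dg+*_3dg)$ is self-dual and vanishes exactly on the $t$–axis. Let $\theta$ be the angular coordinate in the $(x_1,x_2)$–plane. On $\{|x|=R\}$ one computes
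$$\lambda_0\wedge d\lambda_0=\tfrac12(R^4+3x_3^4)\,dt\wedge dx_3\wedge d\theta .$$
So $\lambda_0$ is a positive contact form on the boundary of each tube $\{|x|\le R\}$.

Let $N_+$ and $N_-$ be the quotients of $\{|x|\le2\}$ by
$$(t,x_1,x_2,x_3)\sim(t+2\pi,x_1,\pm x_2,\pm x_3).$$
Both are diffeomorphic to $S^1\times B^3$, and $\lambda_0$ defines a contact structure $\xi_0$ on their boundaries. Any other radius gives an isotopic contact structure.

The sphere $S_0=\{t=0\}$ in $\partial N_\pm$ is a convex surface, with contact vector field $\partial_t$. Its positive region $\{g>0\}$ consists of two disks and its negative region is an annulus. Hence $\xi_0$ is overtwisted, and
$$\langle c_1(\xi_0),S_0\rangle=2 \tag{1}$$
when $S_0$ is cooriented by $\partial_t$. See [13] for these facts about convex surfaces.

An *overtwisted splitting* of a compact oriented 4–manifold $X$ is a decomposition $X=N\cup W$, together with a closed 2–form $\omega$ on $X$, such that:

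1. $N$ is a disjoint union, possibly empty, of copies of $N_\pm$ in the interior of $X$;
2. $\omega$ is symplectic on $W$, and $\partial X$ is convex;
3. near $N$ we have $\omega=d\lambda$, where $\lambda|_{\partial N}$ is a contact form for $\xi_0$.

Thus $\partial N$ is the concave boundary of $W$. We may attach a piece of the symplectization of $\partial N$ to $W$, regard it as a collar inside $N$, and extend $\lambda$ again over the rest of $N$. This gives a new splitting with the same class $[\omega]$. We call this operation *lengthening* $W$.

**Theorem 2.2** (Gay and Kirby [12], Honda [17]). *If $M$ is closed, connected and oriented, and $a\in H^2(M;\mathbb Q)$ has $a^2>0$, then $M$ has an overtwisted splitting with $[\omega]=a$.*

Indeed, [12] gives a near-symplectic form in every integral class of positive square. By [17], see also [20], this form can be modified near its vanishing circles so that near each it is a positive multiple of $\omega_0$ on $N_+$ or $N_-$. The modification does not affect the cohomology class. Take $N$ to be a union of thin tubes about the circles.

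For manifolds with boundary we use the flexibility of cobordisms with an overtwisted concave end.

**Theorem 2.3** (Eliashberg and Murphy [7, Theorem 1.1]). *Let $W$ be a connected 4–dimensional cobordism between contact manifolds $(\partial_\pm W,\xi_\pm)$, each of which has an overtwisted component. Suppose that the symplectizations of $\xi_\pm$ near $\partial_\pm W$ extend to a non-degenerate 2–form on $W$. Then $W$ has an exact symplectic form, with a global primitive making $(\partial_-W,\xi_-)$ concave and $(\partial_+W,\xi_+)$ convex.*

**Proposition 2.4.** *If $(X,\xi)$ is as in Theorem 1.2, then $X$ has an overtwisted splitting in which $\omega$ is exact and the convex boundary is $(\partial X,\xi)$.*

*Proof.* Choose a metric for which the symplectization of $\xi$ is self-dual near $\partial X$. Extend this form to a section $\eta$ of $\Lambda^+$ that is transverse to zero. We can arrange that its zero set, a union of circles, is non-empty.

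Identify a neighborhood of one circle with $S^1\times B^3$, and identify $\Lambda^+$ there with the trivial $\mathbb R^3$–bundle by $v\mapsto dt\wedge v+*_3v$. The linearization of $\eta$ is then a loop $A(t)$ in $GL_3(\mathbb R)$. The change of coordinates $(t,x)\mapsto(-t,-x)$ reverses the sign of $\det A$, so we may assume that $\det A<0$.

There are two free homotopy classes of such loops. The form $\omega_0$ on $N_+$ gives the constant loop $A_0=\operatorname{diag}(1,1,-2)$. On $N_-$ it gives $R_{t/2}A_0R_{-t/2}$, where $R_t$ is rotation about the $x_1$–axis. This loop is homotopic to $R_tA_0$ and so represents the other class.

We can therefore deform $\eta$ and the metric, without creating new zeros, so that $\eta=\omega_0$ near each circle. Let $N$ be a union of thin tubes about the circles. A non-zero self-dual form is non-degenerate, so Theorem 2.3 applies to the complement $W$ of $N$. Extend the resulting primitive arbitrarily over $N$. ∎

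### 2.3. Approximately holomorphic sections

Let $W$ be a compact codimension zero submanifold of a symplectic manifold $(\widehat W,\omega)$ with a compatible almost complex structure $J$. Let $L$ and $V$ be Hermitian line bundles with connection on $\widehat W$, where $L$ has curvature $-i\omega$.

**Theorem 2.5** (Donaldson [4], Auroux [1], Mohsen [19]). *Given finitely many closed submanifolds $Q_i\subset W$, there are constants $C,\eta>0$ and, for all large $k$, sections $s$ of $V\otimes L^k$ over $W$ satisfying*
$$|s|\le C,\qquad |\nabla s|\le Ck^{1/2},\qquad |\nabla^2s|\le Ck,\qquad |\bar\partial s|\le C,$$
*with the following property. If $Q$ is $W$ or one of the $Q_i$, then at each point of $Q$ either $|s|\ge\eta$, or $\nabla s|_{TQ}$ has a right inverse of norm at most $\eta^{-1}k^{-1/2}$. If $Q$ is a hypersurface, the same holds with $TQ\cap JTQ$ in place of $TQ$.*

The main theorem of [19] achieves this along one closed submanifold, by an arbitrarily small perturbation of a given section. The ambient manifold need not be compact. The statement about hypersurfaces and the twisting by $V$ are discussed in [19, Section 2]. As the condition is open, the submanifolds can be treated one after another. To include $Q=W$, work in $\widehat W\times\mathbb C$, where $W\times\{0\}$ lies in a closed 4–dimensional submanifold, and then restrict to $W\times\{0\}$.

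## 3. Symplectic surfaces with prescribed boundary

In this section we extend a transverse link in a concave boundary to a symplectic surface. The idea is to add to a Donaldson section a holomorphic section that is very large near the concave boundary and very small away from it.

**Proposition 3.1.** *Let $(W,\omega)$ be a compact symplectic 4–manifold with $[\omega]$ rational, with concave boundary $(Y,\xi)$ and convex boundary $Y_+$. Let $E$ be a complex line bundle over $W$. Let $f$ be a section of $E^2|_Y$ that vanishes transversely along a transverse link $B$, with $\nabla f|_\xi$ orientation preserving along $B$.*

*Then, after attaching a piece of the symplectization of $Y$ to $W$, there is a line bundle $E'$ with $E'|_Y\cong E|_Y$ and a section $\sigma$ of $(E')^2$ extending $f$ whose zero set is an adapted symplectic surface. Near $Y$ this surface is the cylinder over $B$.*

*Proof.* After scaling $\omega$ there is a line bundle $L$ with curvature $-i\omega$. Its restriction to $Y$ is torsion, so after scaling again we may assume that $L|_Y$ is trivial.

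Choose a contact form $\alpha$ for $\xi$ whose Reeb field $R$ is tangent to $B$. After scaling $\alpha$ and attaching a piece of the symplectization, $W$ has a collar $[1,5]\times Y$ with $\omega=d(\rho\alpha)$ and concave boundary $\{\rho=1\}$. Over the collar we pull back $E$, a connection on $E$, and $f$ from $Y$.

Choose a compatible $J$ that preserves the contact planes of $Y_+$. On the collar we require that $J$ is independent of $\rho$ on $\xi$, that $J\xi=\xi$ and $J(\rho\partial_\rho)=R$, and that $\nabla f|_\xi$ is complex linear along $B$. Then $\bar\partial f$ vanishes along $[1,5]\times B$. Since $f$ vanishes transversely,
$$|\bar\partial f|\le C|f|. \tag{2}$$
Here and below $C$ and $c$ denote positive constants independent of $k$. The 1–form $\vartheta=d\rho+i\rho\alpha$ has type $(1,0)$ and vanishes on $\xi$.

Over the collar, $L^k$ has a unitary trivialization $e_k$ with
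$$\nabla e_k=-i(k\rho\alpha+\beta_k)e_k,$$
where $\beta_k$ is pulled back from a harmonic 1–form on $Y$. Gauge transformations change $\beta_k$ by elements of a lattice, so we may take the $\beta_k$ to be uniformly bounded. Set
$$h=e^{-2k(\rho-3)}e_k^2,\qquad H=|h|.$$
Then
$$\nabla h=-(2k\vartheta+2i\beta_k)h,\qquad |\bar\partial h|\le CH. \tag{3}$$

Let $s$ be a section of $E^2\otimes L^{2k}$ given by Theorem 2.5 for the submanifolds $Y_0=\{3\}\times Y$, $B_0=\{3\}\times B$ and $Y_+$. Since $B_0$ is 1–dimensional, $|s|\ge\eta$ along $B_0$.

Let $\chi_1(\rho)$ be a cutoff function that vanishes near $\rho=1$ and equals $1$ for $\rho\ge2$ and outside the collar. Let $\chi_2(\rho)$ equal $1$ for $\rho\le4$ and vanish near $\rho=5$ and outside the collar. Put $E'=E\otimes L^k$ and
$$\sigma=\chi_1s+\chi_2fh .$$
We claim that, for large $k$, at every zero $p$ of $\sigma$
$$|\bar\partial\sigma|\le C,\qquad |\nabla\sigma|\ge ck^{1/2}. \tag{4}$$

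Suppose first that $p$ is outside the collar or that $H(p)\le k^{-1}$. Then $\chi_1=1$ near $p$. The term $\chi_2fh$ has size $O(k^{-1})$ and derivative $O(1)$. So $|s(p)|<\eta$, and (4) follows from Theorem 2.5.

In the remaining cases $\chi_2=1$ near $p$, and $|f|H=|\chi_1s|\le C$ at $p$. Together with (2) and (3) this gives the first inequality in (4).

If $H(p)\ge k^2$, then $|f(p)|\le Ck^{-2}$, so $|\nabla f|\ge c$ at $p$. In
$$\nabla\sigma=h\nabla f+f\nabla h+\nabla(\chi_1s)$$
the first term has size at least $ck^2$ and the others are $O(k)$. So (4) holds.

We are left with $k^{-1}\le H(p)\le k^2$. Here $|\rho-3|\le k^{-1}\log k$ and $\chi_1=1$. Since $fh=-s$ at $p$, we have
$$\nabla\sigma=h\nabla f+(2k\vartheta+2i\beta_k)s+\nabla s. \tag{5}$$
Evaluating on $\partial_\rho$ gives $2ks+O(k^{1/2})$. This proves (4) if $|s(p)|\ge Ak^{-1/2}$, for a sufficiently large constant $A$.

So assume that $|s(p)|<Ak^{-1/2}$, and let $p_0\in Y_0$ be the point on the same $\rho$–line as $p$. Then $|s(p_0)|=O(k^{-1/2}\log k)$, which is less than $\eta/2$. This has two consequences.

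First, $|\nabla s|_\xi|\ge ck^{1/2}$ at $p_0$. The bound on $\nabla^2s$ gives the same estimate at $p$, with a smaller $c$.

Second, since $|s|\ge\eta$ on $B_0$ and $|\nabla s|\le Ck^{1/2}$, the distance from $p_0$ to $B_0$ is at least $ck^{-1/2}$. Hence $|f(p)|\ge ck^{-1/2}$, and so $H(p)=|s(p)|/|f(p)|\le C$.

Restricting (5) to $\xi$ now gives $\nabla\sigma|_\xi=\nabla s|_\xi+O(1)$. This finishes the proof of (4).

By (4), $|\bar\partial\sigma|<|\partial\sigma|$ along the zero set when $k$ is large. So $\sigma$ is transverse to zero and its zero set is symplectic [4]. Along $Y_+$ we have $\sigma=s$, and at each zero $\nabla s$ restricts to an almost complex linear isomorphism on the contact plane. So the surface is adapted there. Near $\rho=1$ the section $\sigma$ is a positive multiple of $fe_k^2$, and a constant multiple of $e_k$ gives the required isomorphism $E'|_Y\cong E|_Y$. ∎

## 4. A Lutz twist in the double cover

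We now construct the model. Use coordinates $(t,y,u,v)$ with $y\in\mathbb R/2\pi\mathbb Z$, and let $\widetilde N_\pm$ be the quotient of
$$\{u^2+\sinh^2v+\cos^2y\le4\}$$
by $(t,y,u,v)\sim(t+2\pi,y,\pm u,\pm v)$. This is a disk bundle over the torus $T=\{u=v=0\}$. Define $\varpi\colon\widetilde N_\pm\to N_\pm$ by keeping $t$ and setting
$$x_1+ix_2=\cos(y+iv),\qquad x_3=u .$$
Since $|\cos(y+iv)|^2=\cos^2y+\sinh^2v$, this map is well defined. It is a double cover branched along
$$F=\{x_1=\pm1,\ x_2=0\},$$
with deck transformation $\iota(t,y,u,v)=(t,-y,u,-v)$. It preserves orientation when $\widetilde N_\pm$ is oriented by $\mathrm{vol}=dt\wedge dy\wedge dv\wedge du$. Notice that $\iota$ reverses the orientation of $T$.

The link $B=\partial F$ is tangent to $\partial_t$ and lies in $\{g>0\}$. So it is transverse to $\xi_0$. With its positive orientation it meets $S_0$ in four points, all positively.

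On $\widetilde N_\pm$ consider the 1–form
$$\Lambda=(u^2-v^2)\,dt+2uv\,dy .$$
It satisfies
$$d\Lambda\wedge d\Lambda=8(u^2+v^2)\,\mathrm{vol}. \tag{6}$$
Thus $d\Lambda$ is symplectic off $T$. Its Liouville field $\frac12(u\partial_u+v\partial_v)$ points out along the boundary. With $\phi=\arg(u+iv)$, the contact structure on the boundary is
$$\ker(\cos2\phi\,dt+\sin2\phi\,dy).$$
For $\widetilde N_+$ this is the standard contact 3–torus with one full Lutz twist inserted along a torus.

**Lemma 4.1.** *On $\partial\widetilde N_\pm$ the contact structure $\ker\Lambda$ is isotopic to the contact branched cover of $(\partial N_\pm,\xi_0)$ along $B$.*

*Proof.* Let $S$ be the torus $\{u^2+\sinh^2v+\cos^2y=4\}$, with coordinates $(y,\phi)$, and let $j(y,\phi)=(y,\phi+\pi)$. We work $j$–equivariantly on $\mathbb R\times S$, so that everything descends to both quotients.

Take the form $\tau$ of Section 2.1 to be $j$–invariant and pulled back from $S$. Then both contact forms have the shape $G\,dt+\gamma$, where $G$ is a function and $\gamma$ is a 1–form on $S$, both $j$–invariant. For $\Lambda$ we have $G=u^2-v^2$. For the branched cover we have $G=g\circ\varpi=\frac32u^2-2$.

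Each of these functions is positive along $\{v=0\}$ and vanishes transversely along four curves. The curves are graphs over the $y$–circle, one in each open quadrant of the $(u,v)$–plane. So an equivariant isotopy of $S$ takes one zero set to the other. After applying it and multiplying one form by a positive function, we may assume that the two functions $G$ agree.

The contact condition is
$$dt\wedge(G\,d\gamma+\gamma\wedge dG)>0,$$
and both forms satisfy it for the boundary orientation. For fixed $G$ this condition is convex in $\gamma$. Gray's theorem finishes the proof. ∎

## 5. Split manifolds have symplectic double covers

All the results in the introduction follow from the next theorem.

**Theorem 5.1.** *Let $X=N\cup W$ be an overtwisted splitting of a compact connected oriented 4–manifold, with $[\omega]$ rational. There is a double cover $\pi\colon\widetilde X\to X$, branched along a properly embedded surface with transverse boundary, that carries symplectic forms $\Omega_\delta$ for all small $\delta>0$. Their classes converge to $\pi^*[\omega]$ as $\delta\to0$. For each of them $\partial\widetilde X$ is convex and carries the contact branched cover of $\partial X$.*

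*Proof.* Write $N_1,\dots,N_m$ for the components of $N$ and set $Y=\partial N$. Let $\varpi\colon\widetilde N\to N$ be the union of the covers from Section 4. It has branch locus $F$, with $B=\partial F$, and core tori $T_1,\dots,T_m$.

**Step 1:** *Extend the line bundle of the cover over $W$.* Coorient $B$ by $\xi_0$. By Section 2.1, the cover $\partial\widetilde N\to Y$ is $Y_f$ for a section $f$ of the square of some line bundle $E_Y$, and $f$ induces this coorientation.

Since $B\cdot S_0=4$, the bundle $E_Y$ has degree $2$ on the sphere $S_0$ in each component of $Y$. Line bundles on $S^1\times S^2$ are determined by this degree, so (1) gives $E_Y\cong\xi_0$. Hence $E_Y$ extends over $W$ as $E=\det_{\mathbb C}TW$.

**Step 2:** *Construct the branch surface.* Before applying Proposition 3.1 we add some annuli, which will be used in Step 4.

In $\partial N_j$ the circle $\{t=0,\ x_1=0\}$ is disjoint from $B$. Let $\ell_j$ be a Legendrian knot isotopic to it in the complement of $B$. Choose a contact form $\alpha$ on $Y$ equal to $dz+w\,d\psi$ on a neighborhood $U_j$ of each $\ell_j$. Here $U_j$ is disjoint from $B$, the coordinate $\psi$ runs along $\ell_j$, and $\ell_j=\{w=z=0\}$.

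Consider $[1,2]\times Y$ with the form $d(\rho\alpha)$. In the $(\rho,w)$–plane take the U–shaped arc that descends from $\rho=2$ along $w=-w_0$, crosses over along $\rho=3/2$, and returns along $w=w_0$. Here $w_0$ is small and the corners are rounded. Let $A_j\subset[1,2]\times U_j$ be the annulus in $\{z=0\}$ lying over this arc. The function $\rho w$ is strictly increasing along the arc, so
$$d(\rho\alpha)|_{A_j}=d(\rho w)\wedge d\psi$$
is an area form. Near $\rho=2$ the annulus is the cylinder over a transverse link, and its core is $\{3/2\}\times\ell_j$.

The part of $\{z=0\}$ enclosed by the arc is a cooriented hypersurface bounded by $A_j$. The Pontryagin–Thom construction therefore gives a function $f'\colon[1,2]\times Y\to\mathbb C$ such that:

- $f'$ vanishes transversely along $\bigcup A_j$ and induces the symplectic coorientation;
- $f'=1$ near $\rho=1$ and outside $[1,2]\times\bigcup U_j$;
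- $f'$ is independent of $\rho$ near $\rho=2$.

Apply Proposition 3.1 to $W$, $E$ and the section $ff'|_{\rho=2}$. Then lengthen $W$ further so that it ends with a rescaled copy of $[1,2]\times Y$, and continue the section over this piece by $ff'$.

We obtain a section $\sigma$ over the lengthened $W$ that restricts to $f$ on $Y$. Its zero set $D_W$ is an adapted symplectic surface containing the $A_j$. As $Y_f=\partial\widetilde N$, the covers $\widetilde W=W_\sigma$ and $\widetilde N$ glue to a double cover $\pi\colon\widetilde X\to X$, branched along $D=F\cup D_W$.

**Step 3:** *Construct a closed form that is symplectic away from the tori.* Give $\widetilde W$ the symplectic form $\pi^*\omega+\epsilon\,d\tau$ from Lemma 2.1. Near its concave boundary this form has the primitive $\widetilde\lambda=\pi^*\lambda+\epsilon\tau$.

By Lemma 4.1 there is a diffeomorphism $\Psi$ of $\widetilde N$, equal to the identity near the tori, such that $\Psi^*\Lambda$ and $\widetilde\lambda$ define the same contact structure on $\partial\widetilde N$. For a small constant $\kappa>0$, a piece of the symplectization interpolates between $\kappa\Psi^*\Lambda$ and $\widetilde\lambda$. We absorb this piece into a collar. Then $\widetilde\lambda$ extends over $\widetilde N$ as a 1–form that equals $\kappa\Lambda$ near the tori and whose differential is symplectic elsewhere.

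This defines a closed 2–form $\Omega$ on $\widetilde X$, symplectic off $\bigcup T_j$ and equal to $\kappa\,d\Lambda$ near each $T_j$. The difference $\Omega-\pi^*\omega$ has a global primitive, equal to $\epsilon\tau$ on $\widetilde W$ and to $\widetilde\lambda-\pi^*\lambda$ on $\widetilde N$. So $[\Omega]=\pi^*[\omega]$.

**Step 4:** *The tori are essential.* The disk $\Delta_j=\{t=0,\ x_1=0\}\subset N_j$ is disjoint from $F$. Extend it by the isotopy from its boundary to $\ell_j$, and then by the cylinder $[1,3/2]\times\ell_j$. The result is a disk whose boundary lies on $A_j\subset D$ and whose interior misses $D$.

Orient this disk. It has two lifts to $\widetilde X$, and they have the same boundary. Their difference is a 2–cycle $\Sigma_j$ in the interior of $\widetilde X$.

The lifts of $\Delta_j$ are the fibers $\{t=0,\ y=\pm\pi/2\}$ of the disk bundle $\widetilde N_j\to T_j$. Each meets $T_j$ transversely in one point. They are exchanged by $\iota$, which preserves the orientation of $\widetilde N_j$ and reverses that of $T_j$. So the two intersection points have opposite signs, and
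$$\Sigma_j\cdot T_j=\pm2,\qquad \Sigma_j\cdot T_i=0\quad(i\neq j).$$

A linear combination of forms Poincaré dual to the $\Sigma_j$ is thus a closed 2–form $\nu$, supported in the interior of $\widetilde X$, with $\int_{T_j}\nu=\int_{T_j}dt\wedge dy$ for all $j$. After adding an exact form we may assume that $\nu=dt\wedge dy$ near each $T_j$.

**Step 5:** *Perturb.* Choose a tubular neighborhood of each $T_j$ on which $\Omega=\kappa\,d\Lambda$ and $\nu=dt\wedge dy$. Let $\mu$ be the closed 2–form supported in these neighborhoods and given there by $b\,dv\wedge du$. Here $b\ge0$ is a bump function of $u^2+v^2$ with $b(0)>0$. Set
$$\Omega_\delta=\Omega+\delta(\nu+\mu).$$

We have $d\Lambda\wedge dt\wedge dy=0$ and $d\Lambda\wedge dv\wedge du=0$. So on the chosen neighborhoods (6) gives
$$\Omega_\delta\wedge\Omega_\delta=\bigl(8\kappa^2(u^2+v^2)+2\delta^2b\bigr)\,\mathrm{vol},$$
which is positive for every $\delta\neq0$. On the compact complement of these neighborhoods $\Omega$ is symplectic, and hence so is $\Omega_\delta$ for small $\delta$.

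Near $\partial\widetilde X$ the form $\Omega_\delta$ is the one given by Lemma 2.1. Finally, $[\Omega_\delta]$ tends to $[\Omega]=\pi^*[\omega]$ as $\delta\to0$. ∎

*Proof of Theorems 1.1 and 1.2.* If $b^+(M)>0$, then $M$ has a rational class of positive square. Apply Theorem 5.1 to the splittings given by Theorem 2.2 and Proposition 2.4, respectively. ∎

*Proof of Corollary 1.3.* By a theorem of Etnyre and Honda [10], there is a Stein cobordism from an overtwisted $S^3$ to the given contact manifold. Proposition 2.4 gives an exact overtwisted splitting of $B^4$ with this $S^3$ as its convex boundary. Attaching the cobordism produces an exact overtwisted splitting whose convex boundary is the given contact manifold. Now apply Theorem 5.1. ∎

**Remark 5.2.** When $N$ is non-empty, the forms $\Omega_\delta$ are not invariant under the deck transformation. The tori $T_j$ are symplectic, and $\iota$ reverses their orientations. The change of cohomology class in Step 5 is forced by the model, since Eliashberg [5] showed that the contact 3–torus $\partial\widetilde N_+$ has no strong symplectic filling.
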